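\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\usepackage{enumitem}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{announcethm}{Theorem}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{conv}[thm]{Convention}

\DeclareMathOperator{\Chow}{CH}
\DeclareMathOperator{\Cyc}{Z}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\Dsg}{D_{sg}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Kzero}{K_0}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
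\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\newcommand{\stab}{\text{-}\mathrm{stab}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}
\title{Tensor triangular cycles in modular representation theory,\\ Gauss maps and constant Jordan type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Let $E$ be an elementary abelian $p$-group of rank $r$. We construct a map from Balmer's tensor triangular cycle groups of the stable module category of $E$ to the algebraic cycles modulo $p$ on its spectrum $\PP^{r-1}$. It respects rational equivalence and turns tensor products into intersection products. We then determine its image. The map is onto for $p=2$, whereas for odd $p$ a subvariety occurs if and only if its Gauss map has zero differential. This settles, for every support variety, whether the classical divisibility bound on the dimension of a module is sharp. The proof rests on a differential form which is attached to a module by means of a trace. The same trace proves Rickard's conjecture on modules of constant Jordan type, and related arguments prove the conjectures of Suslin and of Carlson, Friedlander and Pevtsova on such modules.
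\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
In \cite{Bal13}, Balmer proposed cycle groups $\Cyc^{\Delta}_s(\cC)$ and Chow groups $\Chow^{\Delta}_s(\cC)$ for a tensor triangulated category $\cC$, in order to make intersection theory available outside of algebraic geometry. The theory was developed by Klein. He recovered the classical Chow groups of smooth varieties \cite{Kle16a}, obtained an intersection product under a Gersten-type hypothesis \cite{Kle16b}, and introduced relative groups which cover singular varieties and cycles with prescribed support \cite{Kle15}. Sheaves of non-commutative algebras were treated in \cite{BK16}.

A basic test case for this program is the stable module category $\cC=kE\stab$ of an elementary abelian $p$-group $E$ of rank $r$, over an algebraically closed field $k$ of characteristic $p$. Its spectrum is $\PP^{r-1}$, so that there are two kinds of cycles to compare, the tensor triangular and the algebraic ones. The computations in \cite{Kle16a} cover cyclic groups and the Klein four-group, where the spectrum has dimension at most one. In this article we carry out the comparison for all $p$ and $r$. The first step is to attach multiplicities in $\FF_p$ to the components of a support variety.

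\begin{announcethm}[\ref{thmcyclemap} and \ref{thmproduct}]
For $0\le s\le r-1$ and $c=r-1-s$ there is a homomorphism
\[\cyc\colon \Cyc^{\Delta}_s(kE\stab)\longrightarrow \Cyc_s(\PP^{r-1})\otimes\FF_p\]
which induces a surjection on Chow groups. If the support of a module $M$ has dimension at most $s$, then $\deg\cyc(M)\equiv \dim(M)/p^c \pmod p$. If the supports of $M$ and $N$ meet properly, then $\cyc(M\otimes N)=\cyc(M)\cdot\cyc(N)$.
\end{announcethm}

By a theorem of Carlson \cite{Car84}, every closed subset of $\PP^{r-1}$ is the support of a module. One might therefore expect that every algebraic cycle comes from a tensor triangular one. Our main result is that this fails for odd $p$, and that the only obstruction is of a differential-geometric nature. We say that a subvariety has \emph{Gauss rank zero} if the map which sends a smooth point to its embedded tangent space has zero differential. Linear subspaces and Fermat hypersurfaces of degree $p+1$ have this property, while smooth conics in odd characteristic do not.

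\begin{announcethm}[\ref{thmimage}]
If $p=2$, the map $\cyc$ is surjective. If $p$ is odd, its image is spanned by the subvarieties of Gauss rank zero.
\end{announcethm}

The theorem has a consequence which does not mention cycles. It is classical that $p^c$ divides the dimension of a module whose support has codimension $c$; see \cite{Car93,Ben17} for this circle of ideas, and \cite{Put25} for related questions over Artinian complete intersections. We can now say exactly when this bound is attained.

\begin{announcethm}[Corollary \ref{cordimension}]
Let $p$ be odd and let $Z\subset\PP^{r-1}$ be a non-empty closed subset of codimension $c$. There is a $kE$-module supported in $Z$ whose dimension is not divisible by $p^{c+1}$ if and only if $Z$ has a component of codimension $c$ which has Gauss rank zero and degree prime to $p$.
\end{announcethm}

The key case is that of a module which is generically free. We use a trace over $k[t]/(t^p)$ to attach a rational $1$-form to such a module. Its residues are the multiplicities of the cycle, and it is annihilated by all partial derivatives of order $p$. This is the source of the condition on the Gauss map.

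The same form exists when the generic Jordan type of a module merely has a gap, and it has no poles if the Jordan type is constant. This observation leads to the last part of the article, which concerns the modules of constant Jordan type of Carlson, Friedlander and Pevtsova \cite{CFP08}.

\begin{announcethm}[\ref{thmrickard}, \ref{thmsuslin} and \ref{thmcfp}]
Let $r\geq 2$ and let $M$ be a $kE$-module of constant Jordan type, with $a_i$ blocks of length $i$ for $1\le i\le p$.
\begin{enumerate}[label=(\roman*)]
\item If $1\le j\le p-1$ and $a_j=0$, then $p$ divides $a_{j+1}+\dots+a_p$.
\item If $2\le j\le p-1$ and $a_j\neq 0$, then $a_{j-1}\neq0$ or $a_{j+1}\neq 0$.
\item If $p\ge5$, $a_2=1$ and $a_3=\dots=a_{p-1}=0$, then $a_1\ge r-1$.
\end{enumerate}
\end{announcethm}

These statements were conjectured by Rickard, by Suslin, and by Carlson, Friedlander and Pevtsova, respectively (see \cite{CFP08,Ben17}). The closest earlier results that we know of are the following. Benson proved (i) for $j=1$, and hence for $j=p-1$ \cite{Ben14}. He also excluded a single non-projective block of length between $2$ and $p-2$ \cite{Ben10}, and Baland studied the case of two non-projective blocks \cite{Bld11}.

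We do not determine the kernel of the cycle map, which is infinite in general (Remark \ref{remkernel}).

\section{Preliminaries}

\subsection{Tensor triangular cycles}
Let $\cC$ be an essentially small rigid tensor triangulated category with noetherian spectrum $\Spc(\cC)$, see \cite{Bal05}. We write $\cC_{(s)}$ for the thick subcategory of objects whose support has Krull dimension at most $s$, and $(-)^{\natural}$ for idempotent completion.

\begin{dfn}[see \cite{Bal13,Kle16a}]
The group of \emph{$s$-dimensional cycles} of $\cC$ is
\[\Cyc^{\Delta}_s(\cC):=\Kzero\big((\cC_{(s)}/\cC_{(s-1)})^{\natural}\big).\]
The \emph{Chow group} $\Chow^{\Delta}_s(\cC)$ is its quotient by the image of $\ker\big(\Kzero(\cC_{(s)})\to\Kzero(\cC_{(s+1)})\big)$.
\end{dfn}

The same formulas can be applied to the subcategory of objects supported in a closed subset $Z\subset\Spc(\cC)$. If $\cC=kE\stab$ and $\cT$ is the stable category of all $kE$-modules, they give the relative groups $\Cyc^{\Delta}_s(\cT,\cT_Z)$ and $\Chow^{\Delta}_s(\cT,\cT_Z)$ of \cite{Kle15}. The inclusion of the subcategory induces a map $\iota_s\colon\Chow^{\Delta}_s(\cT,\cT_Z)\to\Chow^{\Delta}_s(\cC)$.

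We will control idempotent completions by the following case of Thomason's theorem.

\begin{thm}[{\cite[Theorem 2.1]{Tho97}}]\label{thmthomason}
Let $\mathcal{D}$ be an essentially small triangulated category. An object of $\mathcal{D}^{\natural}$ whose class in $\Kzero(\mathcal{D}^{\natural})$ is zero is isomorphic to an object of $\mathcal{D}$.
\end{thm}

\subsection{Rank varieties}

\begin{conv}
The field $k$ is algebraically closed of characteristic $p>0$. Modules are finite-dimensional and subvarieties are closed and integral. For a vector space $W$ with basis $z_1,\dots,z_r$ we put
\[A(W):=\Sym(W)/(z_1^p,\dots,z_r^p),\]
which does not depend on the basis. We identify $kE$ with $A:=A(W)$ by $z_i=g_i-1$, for a basis $g_1,\dots,g_r$ of $E$. We write $\cC:=A\stab$, and $\PP:=\PP(W)$ for the space of lines in $W$. The letters $s$ and $c$ denote non-negative integers with $s+c=r-1$.
\end{conv}

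For $0\neq v\in W$ the subalgebra $k[v]\subset A$ is isomorphic to $k[t]/(t^p)$. The \emph{rank variety} of an $A$-module $M$ is
\[\supp(M):=\{[v]\in\PP : M \text{ is not free over } k[v]\}.\]
It is closed, and it commutes with extension of $k$. If $\Lambda\subset W$ is a subspace, we write $M|_{\Lambda}$ for the restriction of $M$ to $A(\Lambda)$. Its rank variety is $\supp(M)\cap\PP(\Lambda)$. The following facts are standard, see also \cite{Ben17}.

\begin{thm}\label{thmfacts}
Let $M$ and $N$ be $A$-modules.
\begin{enumerate}[label=(\roman*)]
\item $M$ is free if and only if $\supp(M)=\emptyset$ \cite{Dad78}.
\item If $u$ lies in the radical of $A$ and has linear part $v\neq0$, then $M$ is free over $k[u]$ if and only if it is free over $k[v]$ \cite{Car83}.
\item $\supp(M\otimes N)=\supp(M)\cap\supp(N)$. If this set is empty, then all stable $\Ext$-groups between $M$ and $N$ vanish \cite{Car83,AS82}.
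\item If $\supp(M)$ is a disjoint union of closed subsets $Z_1$ and $Z_2$, then $M=M_1\oplus M_2$ with $\supp(M_i)=Z_i$ \cite{Car84}.
\item There is a homeomorphism $\Spc(\cC)\cong\PP$ which identifies supports with rank varieties \cite{AS82,BCR97,Bal05}.
\end{enumerate}
\end{thm}

We note three consequences. First, if $M\in\cC_{(s)}$, there is a subspace $\Lambda$ of dimension $c$ such that $\PP(\Lambda)$ misses $\supp(M)$. Then $M|_\Lambda$ is free, and so $p^c$ divides $\dim M$. Secondly, a module with finite support decomposes as
\[M\cong\bigoplus_{x\in\supp(M)}M_x\oplus(\text{free}),\qquad \supp(M_x)=\{x\}.\]
We put $M_x=0$ for $x\notin\supp(M)$. By (iii), $M\mapsto M_x$ is an exact functor on $\cC_{(0)}$. Thirdly, for modules $M$ over $A(W_1)$ and $N$ over $A(W_2)$, the support of the external product $M\boxtimes N$ is the join $\supp(M)*\supp(N)\subset\PP(W_1\oplus W_2)$. Indeed, $M\boxtimes N$ is the tensor product of the two inflations.

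Recall also that the dimension induces an isomorphism $\Kzero(\cC)\cong\mathbb{Z}/p^r$.

\subsection{Generic linear sections and Gauss maps}
Let $K$ be an algebraically closed extension of $k$. A subspace $\Lambda\subset W_K$ is \emph{generic} (over $k$) if the corresponding $K$-point of the Grassmannian of $W$ lies over its generic point.

\begin{lma}\label{lmageneric}
Let $\Lambda\subset W_K$ be generic of dimension $c+1$. Then $\PP(\Lambda)$ misses every closed subset of $\PP$ of dimension less than $s$. It meets each $s$-dimensional subvariety $X\subset\PP$ transversally in $\deg X$ smooth points. For fixed $X$, any two triples $(K,\Lambda,x)$ with $x\in\PP(\Lambda)\cap X_K$ become equal under suitable $k$-embeddings of the two fields into a common extension.
\end{lma}
\begin{proof}
The first two claims follow from a dimension count and Bertini's theorem. The variety of pairs $(\Lambda,x)$ with $x\in X\cap\PP(\Lambda)$ is a Grassmann bundle over $X$. It is irreducible of dimension $(c+1)s$, which is also the dimension of the Grassmannian. Hence each of our pairs lies over its generic point, and we can amalgamate the two fields over its function field.
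\end{proof}

For a smooth point $x$ of an $s$-dimensional subvariety $X\subset\PP$, let $T_x\subset W$ be the tangent space to the affine cone over $X$ along the line $x$. The \emph{Gauss map} is $\gamma\colon x\mapsto T_x$. Its differential at $x$ takes values in $\Hom(T_x,W/T_x)$.

\begin{dfn}[cf.\ \cite{FFK10}]
The subvariety $X$ has \emph{Gauss rank zero} if $d\gamma$ vanishes identically.
\end{dfn}

\begin{ex}\label{exgauss}
Linear subspaces have Gauss rank zero, in particular points and $\PP$ itself. If $X$ is a hypersurface with irreducible equation $F$, then $\gamma$ is given by $dF$. Hence $X$ has Gauss rank zero if and only if the Hessian of $F$ vanishes on $T_x\times T_x$ for general $x\in X$. This holds for $F=\sum\lambda_i^{p+1}$, and fails for a smooth conic if $p$ is odd.
\end{ex}

\section{The cycle map and intersection products}
Let $X\subset\PP$ be a subvariety of dimension $s$, and choose $(K,\Lambda,x)$ as in Lemma \ref{lmageneric}. If $M\in\cC_{(s)}$, then $M_K|_{\Lambda}$ has finite support. We obtain an exact functor
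\[\rho_x\colon\cC_{(s)}\longrightarrow A(\Lambda)\stab,\qquad M\longmapsto (M_K|_{\Lambda})_x.\]
It annihilates all modules whose support does not contain $X$, in particular those of $\cC_{(s-1)}$. Its target is idempotent complete, so it extends to $(\cC_{(s)}/\cC_{(s-1)})^{\natural}$. Its values are supported in $\{x\}$. Their dimensions are therefore divisible by $p^c$, and they are well defined and additive on triangles modulo $p^{c+1}$.

\begin{dfn}
The \emph{multiplicity} along $X$ of an object $M$ of $(\cC_{(s)}/\cC_{(s-1)})^{\natural}$ is
\[m_X(M):=p^{-c}\dim_K\rho_x(M)\in\FF_p.\]
The \emph{cycle map} is
\[\cyc\colon\Cyc^{\Delta}_s(\cC)\longrightarrow\Cyc_s(\PP)\otimes\FF_p,\qquad [M]\longmapsto\sum_X m_X(M)\,[X].\]
\end{dfn}

By Lemma \ref{lmageneric}, the multiplicity does not depend on $(K,\Lambda,x)$. It is also unchanged if $k$ is replaced by an algebraically closed extension, since a subspace which is generic over the larger field is generic over $k$.

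\begin{thm}\label{thmcyclemap}
For every $M\in\cC_{(s)}$ we have
\begin{equation}\label{eqbezout}
\deg\cyc(M)=p^{-c}\dim M\quad\text{in }\FF_p.
\end{equation}
The cycle map induces a surjection $\Chow^{\Delta}_s(\cC)\to\Chow_s(\PP)\otimes\FF_p=\FF_p$.
\end{thm}
\begin{proof}
Each $s$-dimensional component $X$ of $\supp(M)$ contributes $\deg X$ summands to the decomposition of $M_K|_\Lambda$. Each of them has dimension $p^c m_X(M)$ modulo $p^{c+1}$. What remains is free, so its dimension is divisible by $p^{c+1}$. This proves \eqref{eqbezout}.

Every element of $\Kzero(\cC_{(s)})$ is the class of a module $M$. If it vanishes in $\Kzero(\cC_{(s+1)})$, then $p^r$ divides $\dim M$. As $c<r$, the cycle $\cyc(M)$ then has degree zero, so $\cyc$ respects rational equivalence. Finally, if $T\subset W$ has dimension $s+1$, the module $A/TA$ has support $\PP(T)$ and dimension $p^c$. Its cycle has degree one.
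\end{proof}

In order to treat tensor products, we have to compute multiplicities on sections which are not generic. We first show that zero-dimensional cycles behave well in families.

\begin{lma}\label{lmaspecialization}
Let $R=k[[\tau]]$ and let $\mathcal{M}$ be an $A\otimes R$-module which is free of finite rank over $R$. Assume that $M_0:=\mathcal{M}/\tau\mathcal{M}$ has finite support. Then the geometric generic fibre $M_\eta$ has finite support, and $\cyc(M_\eta)$ specializes to $\cyc(M_0)$.
\end{lma}
\begin{proof}
Freeness over $k[v]$ is a maximal rank condition on $v^{p-1}$. Hence every point of $\supp(M_\eta)$ specializes to a point of $\supp(M_0)$. In particular $\supp(M_\eta)$ misses a hyperplane, so it is finite. If $\supp(M_0)$ has at most one point, the lemma now follows from \eqref{eqbezout}.

It therefore suffices to lift to $\mathcal{M}$ an idempotent $e\in\End_A(M_0)$ whose image and kernel have disjoint supports. This is done in the usual way. Suppose that $e$ has been lifted to an $A$-linear idempotent modulo $\tau^n$, and lift that to an $R$-linear idempotent $\tilde e$ modulo $\tau^{n+1}$. Then $\delta(a):=\tau^{-n}[a,\tilde e]$ is a derivation $A\to\End_k(M_0)$. It satisfies $\delta=e\delta+\delta e$, so its values are off-diagonal with respect to $e$. By Theorem \ref{thmfacts}(iii) there is an off-diagonal $h$ with $\delta(a)=[a,h]$ for all $a$. Then $\tilde e-\tau^nh$ is an $A$-linear idempotent modulo $\tau^{n+1}$. We conclude by passing to the limit.
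\end{proof}

\begin{prop}\label{proprestriction}
Let $W_0\subset W$ be a subspace of dimension at least $c+1$, and let $\varphi\colon A(W_0)\to A$ be an algebra homomorphism whose linear part is the inclusion. Let $M\in\cC_{(s)}$, and assume that $\supp(M)\cap\PP(W_0)$ has codimension at least $c$ in $\PP(W_0)$. Then
\[\cyc(\varphi^*M)=\cyc(M)\cdot\PP(W_0)\]
as cycles of codimension $c$ on $\PP(W_0)$.
\end{prop}
\begin{proof}
By Theorem \ref{thmfacts}(ii), the support of $\varphi^*M$ is $\supp(M)\cap\PP(W_0)$. Both sides of the formula are determined by their intersections with a generic $c$-dimensional linear subspace of $\PP(W_0)$. After enlarging $k$, we may thus assume that $\dim W_0=c+1$.

Let $\psi\colon W_0\to W_K$ be a linear map whose matrix entries are algebraically independent over $k$. Every element of the radical of $A$ has zero $p$-th power. Hence $w\mapsto(1-\tau)\varphi(w)+\tau\psi(w)$, for $w\in W_0$, defines a family of algebra homomorphisms $\varphi_\tau$ over $K[\tau]$. Let $\Lambda_\tau$ be the image of the linear part of $\varphi_\tau$.

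The formula holds for $\tau=1$ by the definition of $\cyc$. Since $\PP(\Lambda_1)$ meets $\supp(M)$ transversally, specialization from the geometric generic value of $\tau$ to $\tau=1$ is a bijection on the points of intersection. By Lemma \ref{lmaspecialization}, the formula holds for generic $\tau$. We now specialize to $\tau=0$. On the left we use the lemma again, and on the right the compatibility of proper intersections with specialization \cite[Section 11.1]{Ful98}.
\end{proof}

\begin{thm}\label{thmproduct}
Let $M$ and $N$ be modules whose supports have codimension at least $c_1$ and $c_2$, where $c_1+c_2\le r-1$. Assume that $\supp(M)\cap\supp(N)$ has codimension at least $c_1+c_2$. Then
\[\cyc(M\otimes N)=\cyc(M)\cdot\cyc(N),\]
where the three cycles are taken in codimensions $c_1+c_2$, $c_1$ and $c_2$.
\end{thm}
\begin{proof}
We first show that $\cyc(M\boxtimes N)$ is the join $\cyc(M)*\cyc(N)$. Let $X$ and $Y$ be components of the two supports, of codimensions $c_1$ and $c_2$. Choose generic subspaces $\Lambda_1,\Lambda_2\subset W_K$ of dimensions $c_1+1$ and $c_2+1$, and points $x\in\PP(\Lambda_1)\cap X_K$ and $y\in\PP(\Lambda_2)\cap Y_K$. Let $H$ be a general hyperplane in $\Lambda_1\oplus\Lambda_2$. Then $\PP(H)$ meets $\supp(M\boxtimes N)$ in finitely many points. One of them lies on the line through $x$ and $y$, and at this point $\PP(H)$ is transversal to $X*Y$. The summand of $(M\boxtimes N)_K|_H$ at this point is the restriction of $\rho_x(M)\boxtimes\rho_y(N)$. Proposition \ref{proprestriction} gives $m_{X*Y}(M\boxtimes N)=m_X(M)\,m_Y(N)$, as claimed.

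The module $M\otimes N$ is the restriction of $M\boxtimes N$ along the comultiplication, whose linear part is the diagonal $W\to W\oplus W$. The intersection of a join with the diagonal linear subspace is the intersection product \cite[Example 8.4.5]{Ful98}. Another application of Proposition \ref{proprestriction} finishes the proof.
\end{proof}

\section{The differential form of a generically free module}
\label{sectionform}
In this section $p$ is odd, $r\ge2$, and $M$ is a module with $\supp(M)\neq\PP$. Let $U\subset W$ be the dense open set of all $v\ne0$ such that $M$ is free over $k[v]$, and put $n:=\dim(M)/p$.

\begin{dfn}
For $v\in U$ and $w\in W$, view $M$ as a free $k[t]/(t^p)$-module on which $t$ acts as $v$. We define $\omega_v(w)\in k$ as the coefficient of $t$ in the trace of $w$ on this module.
\end{dfn}

Let $\lambda_1,\dots,\lambda_r$ be the coordinates on $W$ and put $\ell:=\sum\lambda_iz_i$. With $t$ acting as $\ell$, the sheaf $M\otimes\cO_U$ is locally free over $\cO_U[t]/(t^p)$. Hence $\omega=\sum\omega_i\,d\lambda_i$ is a regular $1$-form on $U$. It is additive on direct sums, and it commutes with extension of $k$ and with restriction to subspaces of $W$ which meet $U$. Moreover
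\begin{equation}\label{eqeuler}
\omega_v(v)=n\qquad\text{for all }v\in U.
\end{equation}

We now differentiate this form. Put $L:=k(\lambda_1,\dots,\lambda_r)$ and $B:=L[t]/(t^p)$. The ring $B$ carries the commuting derivations $\partial_j:=\partial/\partial\lambda_j$ and $\partial_t$. The latter is well defined because we are in characteristic $p$, and it satisfies $\partial_t^p=0$. Fix a basis of the free $B$-module $M\otimes L$. We denote an element $a\in A$ and its matrix in $\mathrm{Mat}_n(B)$ by the same letter, and write $a':=\partial_ta$. Thus $\omega_i=\tr(z_i')|_{t=0}$.

\begin{lma}\label{lmatransport}
There are matrices $C_j\in\mathrm{Mat}_n(B)$ such that $\partial_ja=-z_ja'+[a,C_j]$ for all $a\in A$.
\end{lma}
\begin{proof}
The operator $D_j:=\id_M\otimes\,\partial/\partial\lambda_j$ on $M\otimes L$ commutes with $A$, and $[D_j,\ell]=z_j$. It follows that
\[D_j(fm)=fD_j(m)+(\partial_jf)m+f'z_jm\qquad(f\in B,\ m\in M\otimes L).\]
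The operator $\partial_j+z_j\partial_t$ on $B^n$ obeys the same rule. So $C_j:=D_j-\partial_j-z_j\partial_t$ is $B$-linear. Since $z_j$ commutes with $a$, we get $0=[D_j,a]=\partial_ja+z_ja'+[C_j,a]$.
\end{proof}

The next lemma is the point at which the parity of $p$ matters.

\begin{lma}\label{lmabraid}
For all $a_1,a_2,a_3\in A$ we have $\tr([a_1,a_2']\,a_3')=0$.
\end{lma}
\begin{proof}
Differentiating $[a_1,a_2]=0$ gives $[a_1,a_2']=[a_2,a_1']$. So the expression is symmetric in $a_1,a_2$. It also equals $\tr(a_1[a_2',a_3'])$, which is antisymmetric in $a_2,a_3$. The relation $(12)(23)(12)=(23)(12)(23)$ in the symmetric group now shows that it equals its own negative.
\end{proof}

\begin{prop}\label{propequation}
For all $a,b\in A$ and all $j$ we have
\begin{equation}\label{eqconservation}
\partial_j\tr(ab')=-\partial_t\tr(az_jb').
\end{equation}
Consequently, for each $i$:
\begin{enumerate}[label=(\roman*)]
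\item all partial derivatives of order $p$ of $\omega_i$ vanish, including the mixed ones;
\item $\partial_i^{p-1}\omega_i=-\omega_i^p$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma \ref{lmatransport},
\[\partial_j\tr(ab')=-\tr\big(z_ja'b'+az_j'b'+az_jb''\big)+\tr\big([a,C_j]b'+a[b',C_j]\big)+\tr\big(a[b,C_j']\big).\]
The second trace is $\tr([ab',C_j])=0$ and the third is $\tr([a,b]C_j')=0$. In the first one, Lemma \ref{lmabraid} allows us to replace $z_ja'b'$ by $a'z_jb'$. This proves \eqref{eqconservation}. By induction we obtain, for every multi-index $\alpha$,
\[\partial^{\alpha}\tr(z_i')=(-\partial_t)^{|\alpha|}\tr(z^{\alpha}z_i').\]
Statement (i) follows because $\partial_t^p=0$.

Since $(p-1)!=-1$, the same formula shows that $-\partial_i^{p-1}\omega_i$ is the coefficient of $t^{p-1}$ in $\tr(z_i^{p-1}z_i')$. Now let $y$ be a square matrix of polynomials in $t$ over any commutative ring. The coefficient of $t^{p-1}$ in $\tr(y^{p-1}y')$ equals the coefficient of $t^p$ in $\tr(y^p)$. Indeed, it suffices to check this over a polynomial ring over $\mathbb{Z}$, where it follows from $\tr(y^p)'=p\tr(y^{p-1}y')$. In characteristic $p$ we have $\tr(y^p)=\tr(y)^p$. Taking for $y$ a lift of $z_i$ to $\mathrm{Mat}_n(L[t])$, we obtain (ii).
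\end{proof}

We can now identify $\omega$ with the logarithmic differential of the cycle of $M$.

\begin{prop}\label{proplog}
Let $X$ run through the irreducible hypersurfaces in $\PP$, and let $F_X$ be an irreducible equation for $X$. Then
\[\omega=\sum_X m_X(M)\,\frac{dF_X}{F_X}.\]
\end{prop}
\begin{proof}
Suppose first that $r=2$ and that $\supp(M)$ is contained in the point $\lambda_1=0$. Then $\omega_2$ is a polynomial in $\lambda_2$ with coefficients in $k[\lambda_1^{\pm1}]$. Comparing degrees in $\lambda_2$ in Proposition \ref{propequation}(ii), we find $\omega_2=0$. By \eqref{eqeuler}, $\omega=n\,d\lambda_1/\lambda_1$. In particular $\omega=0$ for a free module.

In general, let $\Lambda\subset W_K$ be a generic plane. For $x\in\PP(\Lambda)$, let $l_x$ be a linear form on $\Lambda$ with kernel $x$. Applying the first case to the summands of $M_K|_\Lambda$, we get
\[\omega|_\Lambda=\sum_X m_X(M)\sum_{x\in\PP(\Lambda)\cap X_K}\frac{dl_x}{l_x}.\]
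By Lemma \ref{lmageneric}, $F_X|_\Lambda$ is a scalar multiple of the product of the $l_x$ in the inner sum. The two sides of the asserted formula are therefore rational forms defined over $k$ which agree on a generic plane. Hence they are equal.
\end{proof}

\begin{cor}\label{corhypersurface}
If $X$ is a hypersurface with $m_X(M)\neq0$, then $X$ has Gauss rank zero.
\end{cor}
\begin{proof}
Write $F=F_X$. Let $[v]$ be a smooth point of $X$ which lies on no other component of $\supp(M)$. Choose $w_0,w_1\in T_{[v]}$ and $w_2=\dots=w_p=w\notin T_{[v]}$, and consider the rational function
\[G:=\partial_{w_p}\cdots\partial_{w_1}\Big(\frac{\partial_{w_0}F}{F}\Big)
=\sum_{\Pi}(-1)^{|\Pi|-1}(|\Pi|-1)!\;F^{-|\Pi|}\prod_{I\in\Pi}\partial_IF .\]
Here $\Pi$ runs through the partitions of the set $\{0,\dots,p\}$, and $\partial_I$ is the product of the directional derivatives $\partial_{w_i}$ with $i\in I$. By Propositions \ref{propequation}(i) and \ref{proplog}, $G$ is regular at $v$. So $F^pG$ vanishes at $v$.

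The partition with $p+1$ parts has coefficient $\pm p!=0$. Those with fewer than $p$ parts do not contribute to the value of $F^pG$ at $v$. A partition with $p$ parts consists of one pair and singletons. As $\partial_{w_0}F$ and $\partial_{w_1}F$ vanish at $v$, it contributes only if the pair is $\{0,1\}$. We are left with
\[(\partial_{w_0}\partial_{w_1}F)(v)\cdot(\partial_wF)(v)^{p-1}=0 .\]
The second factor is not zero. Thus the Hessian of $F$ vanishes on $T_{[v]}\times T_{[v]}$, and we conclude by Example \ref{exgauss}.
\end{proof}

\section{The image of the cycle map}
We first extend Corollary \ref{corhypersurface} to all codimensions, and then to the idempotent completion.

\begin{prop}\label{propnecessary}
Let $p$ be odd and $M\in\cC_{(s)}$. If $m_X(M)\neq0$, then $X$ has Gauss rank zero.
\end{prop}
\begin{proof}
We may assume $s\geq1$ and $c\ge2$. Choose algebraically closed fields $k\subset k_1\subset K$ and a subspace $W_0\subset W_{k_1}$ of dimension $c-1$ which is generic over $k$. Choose $\Lambda\subset W_K$ containing $W_0$ such that $\Lambda/W_0$ is a plane which is generic over $k_1$. (We omit extensions of scalars from the notation.) The flag $W_0\subset\Lambda$ is generic over $k$. So $\Lambda$ is generic, and $W_0$ is a generic subspace of codimension two in $\Lambda$.

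It follows that the projection $\pi$ from $\PP(W_0)$ is defined on $\supp(M)$ and is injective on the finite set $\PP(\Lambda)\cap\supp(M)$. Moreover $T_y\cap W_0=0$ for general $y\in X$. So $\bar X:=\pi(X)$ is a hypersurface in $\PP(W/W_0)$, and its tangent space at $\pi(y)$ is $(T_y+W_0)/W_0$ for general $y$.

The module $M$ is free over $A(W_0)$. Consider the $A(W/W_0)$-module $\bar M:=M/W_0M$. If $v\notin W_0$ and $\PP(W_0+\langle v\rangle)$ misses $\supp(M)$, then $M$ is free over $A(W_0+\langle v\rangle)$, so $v$ acts freely on $\bar M$. Hence $\supp(\bar M)\subset\pi(\supp M)$. The same argument applies to each summand $N=(M|_\Lambda)_x$. It shows that $N/W_0N$ is supported in $\{\pi(x)\}$ and has dimension $p^{1-c}\dim N$. The points $\pi(x)$ are distinct, so these are the summands of $\bar M|_{\Lambda/W_0}$. Therefore $m_{\bar X}(\bar M)=m_X(M)\neq0$.

By Corollary \ref{corhypersurface}, the map $y\mapsto T_y+W_0$ has zero differential on $X$. Suppose that $d\gamma\ne0$ at a smooth $k$-point $y$ of $X$. Then some element in the image of $d\gamma$ takes a non-zero value $\nu\in W/T_y$. The subspace $T_y+\langle\nu\rangle$ is defined over $k$ and has codimension $c-1$, so it meets $W_0$ trivially. Thus $\nu$ remains non-zero in $W/(T_y+W_0)$, which is a contradiction.
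\end{proof}

\begin{prop}\label{propsummands}
Proposition \ref{propnecessary} holds for all objects of $(\cC_{(s)}/\cC_{(s-1)})^{\natural}$.
\end{prop}
\begin{proof}
Such an object is a pair $P=(M,e)$, where $M\in\cC_{(s)}$ and $e$ is an idempotent endomorphism of $M$ in the quotient category. Put $\tilde W:=W\oplus ka\oplus kb$ and $\tilde\cC:=A(\tilde W)\stab$. Let $\tilde X:=X*[a]$ be the cone over $X$ with vertex $[a]$. Its tangent spaces are the $T_y\oplus ka$, so it has Gauss rank zero only if $X$ does. It therefore suffices to find a module $\tilde M\in\tilde\cC_{(s+1)}$ with $m_{\tilde X}(\tilde M)=m_X(P)$.

Let $\mathcal{D}\subset\tilde\cC_{(s+1)}$ be the thick subcategory of modules supported in $Z*\PP(ka\oplus kb)$ for some closed $Z\subset\PP$ of dimension less than $s$. Write $A_2:=A(ka\oplus kb)$. The external product induces an exact functor
\[A_2\stab\longrightarrow(\tilde\cC/\mathcal{D})^{\natural},\qquad N\longmapsto P\boxtimes N.\]
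Put $N_a:=A_2/(a)$ and $N_b:=A_2/(b)$, which have supports $\{[a]\}$ and $\{[b]\}$. The class of $N:=N_a\oplus\Sigma N_b$ in $\Kzero(A_2\stab)=\mathbb{Z}/p^2$ is zero. By Theorem \ref{thmthomason}, $P\boxtimes N$ is isomorphic to a module $\tilde M$. In $\tilde\cC/\mathcal{D}$ this module is a retract of $M\boxtimes N$. As both $M\boxtimes N$ and $\mathcal{D}$ lie in $\tilde\cC_{(s+1)}$, so does $\tilde M$.

Choose $(K,\tilde\Lambda,\tilde x)$ for $\tilde X$ as in Lemma \ref{lmageneric}, so that $\dim\tilde\Lambda=c+2$. The functor $\rho_{\tilde x}$ annihilates $\mathcal{D}$ and $M\boxtimes N_b$, because none of their supports contains $\tilde X$. Hence $\rho_{\tilde x}(\tilde M)\cong\rho_{\tilde x}(P\boxtimes N_a)$.

The subspace $\Lambda_0:=\tilde\Lambda\cap(W\oplus ka)_K$ projects isomorphically onto a generic subspace $\Lambda\subset W_K$, and $\tilde x$ maps to a point $x\in\PP(\Lambda)\cap X_K$. The module $M\boxtimes N_a$ is induced from the inflation of $M$ to $A(W\oplus ka)$. Its restriction to $\tilde\Lambda$ is therefore $A(\tilde\Lambda)\otimes_{A(\Lambda_0)}M_K|_\Lambda$, naturally in $M$. It follows that
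\[\rho_{\tilde x}(P\boxtimes N_a)\cong A(\tilde\Lambda)\otimes_{A(\Lambda_0)}\rho_x(P).\]
This module has dimension $p\cdot\dim\rho_x(P)$. Since $\tilde X$ has codimension $c+1$, we get $m_{\tilde X}(\tilde M)=m_X(P)$.
\end{proof}

For the converse we pass to a family of hypersurfaces, as is done in the study of supports over complete intersections (see for instance \cite{Ste14}). Put $Q:=\Sym(W)$. Let $\PP'$ be the projective space of the span of $z_1^p,\dots,z_r^p$ in $Q$, with coordinates $\mu_1,\dots,\mu_r$. The relative Frobenius $\PP\to\PP'$, $[v]\mapsto[v^p]$, is a homeomorphism, and we denote images under it by a prime. Consider
\[\cY:=\Big\{\sum\mu_iz_i^p=0\Big\}\subset\PP'\times\Spec Q .\]
This scheme is flat over $\PP'$, and $i\colon\PP'\times\Spec A\to\cY$ is a regular immersion of codimension $r-1$. We write $\Dsg$ for the bounded derived category of coherent sheaves modulo perfect complexes. Recall that $\cC\simeq\Dsg(\Spec A)$ \cite{Ric89}. We need the following cases of two results of Orlov.

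\begin{thm}\label{thmorlov}
\begin{enumerate}[label=(\roman*)]
\item The functor $\Phi\colon\cC\to\Dsg(\cY)$, $M\mapsto i_*(\cO_{\PP'}\otimes M)$, is an equivalence \cite[Theorem 2.1]{Orl06}.
\item The category $\Dsg(\cY)$ embeds fully faithfully into the quotient of $\mathrm{D}^{\mathrm b}(\mathrm{Qcoh}\,\cY)$ by the bounded complexes of locally free sheaves of arbitrary rank \cite[Proposition 1.13]{Orl04}.
\end{enumerate}
\end{thm}

\begin{lma}\label{lmapoint}
Let $x=[v]\in\PP$, and let $H_x$ be the structure sheaf of $\{x'\}\times\Spec Q/(v)\subset\cY$. Then $\Phi^{-1}(H_x)$ is a shift of $A/(v)$.
\end{lma}
\begin{proof}
On derived categories, $\Phi$ has the right adjoint $\mathbf{R}\Gamma(\PP',i^!(-))$. The functor $i^!$ differs from $\mathbf{L}i^*$ by a line bundle and a shift. The adjoint therefore preserves perfect complexes, and it induces $\Phi^{-1}$. We may assume that $v=z_1$. Near $x'$ the immersion $i$ is cut out by $z_2^p,\dots,z_r^p$. This is a regular sequence on $Q/(v)$ with quotient $A/(v)$.
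\end{proof}

\begin{prop}\label{proprealization}
Let $X\subset\PP$ be a subvariety. Assume that $X$ has Gauss rank zero or that $p=2$. Then there is a module $M$ with $\supp(M)=X$ and $\cyc(M)=[X]$.
\end{prop}
\begin{proof}
Let $s=\dim X$. It suffices to find $M$ with $\supp(M)\subset X$ and $m_X(M)=\pm1$, since the sign can be changed by a shift.

Assume first that $X$ has Gauss rank zero. The ratios of the Pl\"ucker coordinates of $\gamma$ have zero differential, so they lie in $k(X)^p=k(X')$. Hence there is a subbundle of $W\otimes\cO$ on a smooth dense open subset $X'_0\subset X'$ whose fibre at $y'$ is $T_y$. The spaces $\Spec Q/(T_y)$ form a vector bundle over $X'_0$. It is contained in $\cY$, because the fibre of $\cY$ over $y'=[v^p]$ is given by $v^p=0$, and $v\in T_y$. Let $\mathcal{Z}\subset\cY$ be its closure, and choose $M$ with $\Phi(M)\cong\cO_{\mathcal Z}$.

The sheaf $\cO_{\PP'}\otimes M$ is perfect on the part of $\cY$ lying over $\PP'\setminus X'$. Let $[v]\notin X$. Restricting to the fibre over $[v^p]$, we see that $M$ has finite projective dimension over $Q/(v^p)$. This ring is free over $k[t]/(t^p)$ via $t\mapsto v$. So $M$ has finite projective dimension over $k[v]\subset A$, and is therefore free over it. This shows that $\supp(M)\subset X$.

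Now let $\Lambda\subset W_K$ be generic of dimension $c+1$, and let $\cY_\Lambda$ and $\Phi_\Lambda$ be the hypersurface and the equivalence attached to $A(\Lambda)$. The base change of $\cY$ along $\PP(\Lambda)'\to\PP'$ is $\cY_\Lambda\times\mathbb{A}^s$. Its map to $\cY$ has finite Tor-dimension, so derived pull-back is defined on $\Dsg$. By Lemma \ref{lmageneric}, twisted by Frobenius, $\PP(\Lambda)'$ meets $X'$ transversally and only in $X'_0$. The derived pull-back of $\cO_{\mathcal Z}$ is thus the direct sum of the modules $Q_K/(T_x)$, placed at the points $x'$, for $x\in\PP(\Lambda)\cap X_K$.

We push forward along the affine projection $\cY_\Lambda\times\mathbb{A}^s\to\cY_\Lambda$. The perfect complexes on the source are generated, as a thick subcategory, by the pull-backs of the line bundles on $\PP(\Lambda)'$. The direct images of these are locally free. So we obtain a functor from $\Dsg(\cY_\Lambda\times\mathbb{A}^s)$ to the quotient category of Theorem \ref{thmorlov}(ii) for $\cY_\Lambda$. It sends $\cO\otimes M_K$ to $\Phi_\Lambda(M_K|_\Lambda)$. It sends $Q_K/(T_x)$ to $H_x$, because transversality gives $\Lambda/x\cong W_K/T_x$. We conclude that
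\[\Phi_\Lambda(M_K|_\Lambda)\cong\bigoplus_x H_x\quad\text{in }\Dsg(\cY_\Lambda).\]
By Lemma \ref{lmapoint}, $\rho_x(M)$ is a shift of $A(\Lambda/x)$, which has dimension $p^c$. Hence $m_X(M)=\pm1$.

Finally let $p=2$, so that $A$ is the exterior algebra of $W$. By \cite{BGG78}, sending a graded module $M$ to the complex with terms $M_j\otimes\cO(j)$ and differential $\sum\lambda_iz_i$ is an equivalence between the stable category of graded modules and $\mathrm{D}^{\mathrm b}(\mathrm{Coh}\,\PP)$. It commutes with restriction to linear subspaces. Let $M$ correspond to $\cO_X$. Restriction to points shows that $\supp(M)=X$. The module $M_K|_\Lambda$ corresponds to the sum of the skyscraper sheaves at the points $x\in\PP(\Lambda)\cap X_K$. The Koszul complex shows that each of these corresponds to a shift of $A(\Lambda/x)$. Hence $m_X(M)=1$.
\end{proof}

Propositions \ref{propsummands} and \ref{proprealization} together prove our main theorem.

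\begin{thm}\label{thmimage}
Let $0\le s\le r-1$. If $p=2$, the map $\cyc\colon\Cyc^{\Delta}_s(kE\stab)\to\Cyc_s(\PP^{r-1})\otimes\FF_p$ is surjective. If $p$ is odd, its image is spanned by the $s$-dimensional subvarieties of Gauss rank zero. In both cases, every subvariety in the image is the cycle of a module which has this subvariety as its support. \qed
\end{thm}

\begin{cor}\label{cordimension}
Let $p$ be odd and let $Z\subset\PP$ be closed of dimension $s$ and codimension $c$. The following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item There is a module supported in $Z$ whose dimension is not divisible by $p^{c+1}$.
\item The composite $\Chow^{\Delta}_s(\cT,\cT_Z)\xrightarrow{\iota_s}\Chow^{\Delta}_s(\cC)\to\FF_p$ is not zero.
\item Some $s$-dimensional component of $Z$ has Gauss rank zero and degree prime to $p$.
\end{enumerate}
\end{cor}
\begin{proof}
By \eqref{eqbezout}, (i) implies (ii). A class coming from $\Cyc^{\Delta}_s(\cT,\cT_Z)$ has multiplicity zero along subvarieties not contained in $Z$. So (ii) implies (iii) by Proposition \ref{propsummands}. Finally, (iii) implies (i) by Proposition \ref{proprealization} and \eqref{eqbezout}.
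\end{proof}

\begin{ex}
Let $p$ be odd and $r=3$. Every module supported on a smooth conic has dimension divisible by $p^2$. In contrast, the Fermat curve of degree $p+1$ supports a module whose dimension is congruent to $p$ modulo $p^2$.
\end{ex}

\begin{rem}\label{remkernel}
The cycle map is not injective in general. Let $p$ be odd and $r=2$. Modules supported at $[z_2]$ are free over $k[z_1]$. The trace of $z_2$ over $k[z_1]$ is additive on short exact sequences of such modules and vanishes on free $A$-modules. It therefore defines a homomorphism on the summand of $\Cyc^{\Delta}_0(\cC)$ at $[z_2]$. For $\mu\in k$, the module $A/(z_2-\mu z_1^2)$ has trace $\mu z_1^2$, while all of these modules have the same cycle.
\end{rem}

\section{Modules of constant Jordan type}
In this section $p$ is arbitrary and $r\ge2$. We fix a module $M$ of constant Jordan type. We only use that every non-zero $v\in W$ acts on $M$ with the same number $a_i$ of Jordan blocks of length $i$, for $1\le i\le p$.

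The operator $\ell=\sum\lambda_iz_i$ is a map $M\otimes\cO_{\PP}\to M\otimes\cO_{\PP}(1)$, and all of its powers have constant rank. As in \cite{FP11,BP12}, we consider the subbundles $\mathcal{K}_i$ and $\mathcal{I}_i$ of $M\otimes\cO_{\PP}$ whose fibres at $[v]$ are $\ker(v^i)$ and $v^iM$. Their sums and intersections are subbundles as well, since the dimensions of their fibres depend only on the Jordan type. All of them are stable under $A$.

The first part of the following lemma repeats the construction of Section \ref{sectionform}, with $k[t]/(t^2)$ in place of $k[t]/(t^p)$.

\begin{lma}\label{lmatwoblocks}
Let $\cN$ be a vector bundle on $\PP$ with an $\cO_{\PP}$-linear action of $A$. Assume that each non-zero $v\in W$ acts on the fibre $\cN_{[v]}$ with exactly $n$ Jordan blocks, all of length two.
\begin{enumerate}[label=(\roman*)]
\item The prime $p$ divides $n$.
\item If $w\cN_{[v]}\subset v\cN_{[v]}$ for all $w\in W$ and all $v\ne0$, then $n=0$.
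\end{enumerate}
\end{lma}
\begin{proof}
(i) With $t$ acting as $\ell$, the pull-back of $\cN$ to $W\setminus\{0\}$ is locally free of rank $n$ over $\cO[t]/(t^2)$. Let $\omega_i$ be the coefficient of $t$ in the trace of $z_i$. This is a regular function on $W\setminus\{0\}$ which is homogeneous of degree $-1$. In other words, it is a section of $\cO_{\PP}(-1)$, so it vanishes. On the other hand, $\sum\lambda_i\omega_i$ is the coefficient of $t$ in the trace of $t$, which is $n$.

(ii) Let $\mathcal{S}\subset\cN$ be the subbundle with fibres $v\cN_{[v]}$, and put $\mathcal{F}:=\cN/\mathcal{S}$. The operator $\ell$ induces an isomorphism $\mathcal{F}(-1)\cong\mathcal{S}$. By assumption, $z_i$ maps $\cN$ into $\mathcal{S}$. It annihilates $\mathcal{S}$, since $z_iv\cN_{[v]}\subset v^2\cN_{[v]}=0$. So it induces a map $\varphi_i\colon\mathcal{F}\to\mathcal{F}(-1)$, and we have $\sum\lambda_i\varphi_i=\id_{\mathcal F}$. If $\mathcal{F}\neq0$, there is a smallest integer $d$ such that $\mathcal{F}(d)$ has a non-zero global section. Each $\varphi_i$ annihilates this section, which is a contradiction.
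\end{proof}

\begin{thm}[Rickard's conjecture]\label{thmrickard}
If $1\le j\le p-1$ and $a_j=0$, then $p$ divides $a_{j+1}+\dots+a_p$.
\end{thm}
\begin{proof}
Take $\cN:=\mathcal{I}_{j-1}/\mathcal{I}_{j+1}$. Blocks of length less than $j$ contribute nothing to its fibres. Each block of length greater than $j$ contributes one block of length two. Now apply Lemma \ref{lmatwoblocks}(i).
\end{proof}

\begin{thm}[Suslin's conjecture]\label{thmsuslin}
If $2\le j\le p-1$ and $a_{j-1}=a_{j+1}=0$, then $a_j=0$.
\end{thm}
\begin{proof}
Take $\cN:=(\mathcal{K}_j+\mathcal{I}_2)/(\mathcal{K}_{j-2}+\mathcal{I}_2)$. Fix $v\neq0$ and a decomposition of $M$ into Jordan blocks for $v$. Let $M_j$ be the sum of the blocks of length $j$. Blocks of length at most $j-2$ or at least $j+2$ contribute nothing to $\cN_{[v]}$. So the projection onto $M_j$ identifies $\cN_{[v]}$ with $M_j/v^2M_j$, which consists of $a_j$ blocks of length two.

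Let $w\in W$ and $m\in\ker(v^j)$. Since $\mathcal{K}_j$ is a subbundle, $m$ extends to a local section of it. Differentiating in the direction $w$, we find $m_1\in M$ with $jv^{j-1}wm+v^jm_1=0$. As $j$ is invertible in $k$, it follows that $wm\in\ker(v^{j-1})+vM$. The projection of this subspace to $M_j$ is $vM_j$. Thus $w\cN_{[v]}\subset v\cN_{[v]}$, and Lemma \ref{lmatwoblocks}(ii) gives $a_j=0$.
\end{proof}

For the last conjecture we use one more piece of structure, a connection on the non-projective part of $M$.

\begin{thm}[Conjecture of Carlson, Friedlander and Pevtsova]\label{thmcfp}
If $p\ge5$, $a_2=1$ and $a_3=\dots=a_{p-1}=0$, then $a_1\ge r-1$.
\end{thm}
\begin{proof}
Let $d$ be the trivial connection on $M\otimes\cO_{\PP}$, and write $\Omega$ for the cotangent bundle of $\PP$. In a local trivialization of $\cO(1)$, the form $d\ell$ has values in $W$, so it commutes with $\ell$. The Leibniz rule gives
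\[d\mathcal{K}_i\subset\mathcal{K}_{i+1}\otimes\Omega\quad\text{and}\quad d\mathcal{I}_i\subset\mathcal{I}_{i-1}\otimes\Omega.\]
Put $\cN:=\mathcal{K}_2/\mathcal{I}_{p-2}$. Since $p-3\geq2$, inspection of the blocks shows that the natural map $\cN\to\mathcal{K}_3/\mathcal{I}_{p-3}$ is an isomorphism. Hence $d$ induces a connection $\nabla$ on $\cN$.

The fibres of $\cN$ have one block of length two and $a_1$ blocks of length one. Let $\mathcal{S}\subset\mathcal{H}\subset\cN$ be the subbundles whose fibres at $[v]$ are the image and the kernel of $v$. Then $\mathcal{S}$ and $\mathcal{L}:=\cN/\mathcal{H}\cong\mathcal{S}(1)$ are line bundles, and $\mathcal{H}/\mathcal{S}$ has rank $a_1$. We claim that
\begin{equation}\label{eqtransversal}
\nabla\mathcal{S}\subset\mathcal{H}\otimes\Omega.
\end{equation}
Let $m$ be a local section of $\mathcal{K}_2$. Then $d(\ell m)$ lies in $\mathcal{K}_2\otimes\Omega$. Differentiating $\ell^2m=0$ gives $2\ell(d\ell)m=-\ell^2dm$, and therefore
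\[\ell\,d(\ell m)=\ell(d\ell)m+\ell^2dm=\tfrac12\,\ell^2dm .\]
This lies in $(\mathcal{K}_2\cap\mathcal{I}_2)\otimes\Omega=\mathcal{I}_{p-2}\otimes\Omega$, which proves \eqref{eqtransversal}.

The dual bundle, with the dual connection and the flag $\mathcal{H}^{\perp}\subset\mathcal{S}^{\perp}$, also satisfies \eqref{eqtransversal}. Its top quotient is $\mathcal{S}^{\vee}\cong\mathcal{L}^{\vee}(1)$. Passing to it if necessary, we may assume that the degree of $\mathcal{L}$ is prime to $p$.

Consider the sequence of principal parts
\[0\to\mathcal{L}\otimes\Omega\to\mathcal{P}^1(\mathcal{L})\to\mathcal{L}\to0,\]
and let $j^1\colon\mathcal{L}\to\mathcal{P}^1(\mathcal{L})$ be the jet map. The class $h\in\mathrm{H}^1(\PP,\Omega)$ of this sequence is $\pm\deg\mathcal{L}$ times the hyperplane class. So $h^{r-1}\neq0$ in $\mathrm{H}^{r-1}(\PP,\Omega^{r-1})$.

Let $q\colon\cN\to\mathcal{L}$ be the projection. The map $j^1\circ q-(q\otimes\id)\circ\nabla$ from $\cN$ to $\mathcal{P}^1(\mathcal{L})$ is $\cO_{\PP}$-linear and lifts $q$. By \eqref{eqtransversal} it annihilates $\mathcal{S}$. It thus defines a morphism $\cN/\mathcal{S}\to\mathcal{P}^1(\mathcal{L})$ of extensions of $\mathcal{L}$. Consequently $h$ comes from $\mathrm{H}^1(\PP,\mathcal{B})$ along a map $\mathcal{B}\to\Omega$, where $\mathcal{B}:=(\mathcal{H}/\mathcal{S})\otimes\mathcal{L}^{\vee}$. Then $h^{r-1}$ comes from $\mathrm{H}^{r-1}(\PP,\bigwedge^{r-1}\mathcal{B})$. This forces the rank $a_1$ of $\mathcal{B}$ to be at least $r-1$.
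\end{proof}

\begin{rem}
The bound in Theorem \ref{thmcfp} is attained by the quotient of $kE$ by the square of its radical. By restriction to a subgroup, Theorems \ref{thmrickard} and \ref{thmsuslin} hold for modules of constant Jordan type over every finite group of $p$-rank at least two.
\end{rem}

\end{document}
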